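\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\PP}{\mathbb{CP}^2}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Overlapping Schwarz Reflections]{Overlapping Schwarz Reflections\\ and a Linear B\'ezout Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B\'ezout's theorem allows the boundaries of two quadrature domains of degrees $m$ and $n$ to meet in $2mn$ points. We prove that, unless they coincide, they meet in at most $16(m+n)$ points. For non-singular domains whose Schwarz reflections have only attracting fixed points in the closed overlap, the bound improves to $4(m+n)-8$ when $m,n\geq2$, and this is attained by unions of discs. More generally, quadrature domains of total degree $d$ which cover no point more than $p$ times have $O(pd)$ boundary intersections, which is the optimal order in both $p$ and $d$. These results extend the linear bounds of Lee--Makarov to overlapping domains, where there is no single map to iterate. The proofs close up the graphs of the reflections into surfaces in $4$-manifolds and apply the solution of the Thom conjecture.
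\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview.} Throughout, $\Chat$ is the Riemann sphere, $\mathbb{D}$ is the unit disc and $\mathbb{T}=\partial\mathbb{D}$.

\begin{definition} Let $\Omega\subsetneq\Chat$ be a domain with $\Omega=\interior\overline{\Omega}$. We say that $\Omega$ is a \emph{quadrature domain} if there is a continuous map $\sigma:\overline\Omega\to\Chat$, the \emph{Schwarz reflection}, which is anti-holomorphic in $\Omega$ and fixes $\partial\Omega$ pointwise. The \emph{degree} of $\Omega$ is the number of $\sigma$-preimages, with multiplicity, of a point outside $\overline\Omega$.
\end{definition}

Round discs have degree $1$, and a polynomial of degree $d$ which is univalent in $\mathbb{D}$ maps $\mathbb{D}$ onto a quadrature domain of degree $d$. The boundary of a quadrature domain of degree $d$ lies on an algebraic curve of bidegree $(d,d)$ in $(z,\overline z)$. Algebraic geometry therefore gives bounds on its topology which are quadratic in $d$ \cite{Gus88}.

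The main application of the dynamics of Schwarz reflections has been to replace such bounds by linear ones. Lee and Makarov \cite{LM16} showed that for $d\geq3$ the complement has at most $2d-4$ components, and Rashmita and Mukherjee \cite{RM25} showed that the boundary has $O(d)$ singular points. The dynamical systems involved have since been described, in many cases, as conformal matings: see \cite{LLMM23}, \cite{LLM24} for domains with cusps and tangencies, and Lazebnik \cite{Laz26} for the non-singular, hyperbolic case and its degeneration to the former.

All of this work needs the reflections to fit together into one map, so the domains may touch but may not overlap. If a tangency is pushed further, the boundaries cross and the reflection becomes multi-valued. The argument that each complementary component attracts its own critical points then no longer applies. To our knowledge, the only bound available for the number of crossings has been the B\'ezout bound, which was proved for polynomial images of $\mathbb{T}$ by Quine \cite{Qui76}. (Criteria for the absence of overlap are given in \cite{GP24}.) Round discs suggest that much more is true.

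\begin{example}\label{discs} Let $m,n\geq2$. Start with a $4$-cycle coloured alternately red and blue. Repeatedly insert a vertex into a face and join it to the two vertices of the other colour on that face. This produces a planar bipartite graph with $m$ red vertices, $n$ blue vertices and $2(m+n)-4$ edges, the largest possible number. Realize it as the contact graph of a circle packing, and enlarge the discs slightly. The red and blue circles then meet in $4(m+n)-8$ points.

Starting instead from a triangulation with $d\geq3$ vertices, we obtain $d$ discs whose boundaries meet in $6d-12$ points and whose union has $2d-4$ complementary components.
\end{example}

For discs the matching upper bounds come from planarity, together with the fact that two circles meet at most twice \cite{KLPS86}, \cite{Sha91}. Two quadrature domains, however, can be nearly tangent along a long arc, and their shapes alone do not limit the number of crossings there. So we ask:

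\vspace{2mm}

\noindent\emph{Do linear bounds persist when quadrature domains are allowed to overlap?}

\vspace{2mm}

We show that they do. The curves of two quadrature domains meet in $2mn$ complex points, and each interior fixed point of $\sigma_2\circ\sigma_1$ accounts for two of them. It therefore suffices to find $mn-O(m+n)$ such fixed points. We attach pieces of the diagonal to the graphs of the two reflections and obtain a closed surface, on which these fixed points are double points. The minimal genus theorems of Kronheimer--Mrowka \cite{KM94} and Morgan--Szab\'o--Taubes \cite{MST96} then force the double points to be numerous.

Several ingredients are borrowed. Closing up half of a real curve by a piece of the real locus is due to Arnold \cite{Arn71}, and Mikhalkin \cite{Mik97} applied the Thom conjecture to the topology of real curves. Recently Lundberg, Rosen and Zhang \cite{LRZ26} applied it to count zeros of polyanalytic polynomials. Our models are a variant of Viro's flexible curves \cite{Vir86}, and the index formulas of Section \ref{index_sec} are relatives of Rokhlin's complex orientation formula \cite{Rok78}. The random sampling in Section \ref{sampling_sec} follows Clarkson--Shor \cite{CS89} and Sharir \cite{Sha91}. What is added here is the construction of the surfaces for overlapping domains, and the control of the double points which the overlaps create.

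\subsection{Definitions and Notation.} We first recall the algebraic description of a quadrature domain, due to Gustafsson \cite{Gus83} and Sakai \cite{Sak91} (see also Section 2 of \cite{RM25}).

\begin{notation}\label{double} Let $\Omega$ be a quadrature domain of degree $d$. There are a compact Riemann surface $C$, an anti-holomorphic involution $\tau$ of $C$, a compact subsurface $X$ with $C=X\cup\tau X$ and $X\cap\tau X=\partial X=\operatorname{Fix}(\tau)$, and a holomorphic map $r:C\to\Chat$ of degree $d$, so that:
\begin{enumerate}
\item $r$ maps $\interior X$ conformally onto $\Omega$,
\item $r$ is injective on $X$ outside a finite subset of $\partial X$, and
\item $\sigma\circ r=r\circ\tau$ on $X$.
\end{enumerate}
\end{notation}

\begin{definition} A \emph{quadrature set} is a non-empty finite union of disjoint quadrature domains whose boundaries meet pairwise in finite sets. Its degree is the sum of their degrees. The objects $\sigma$, $C$, $\tau$, $X$, $r$ are defined componentwise. The set is \emph{non-singular} if $r$ is injective in a neighborhood of $X$.
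\end{definition}

\begin{definition} An \emph{arrangement} is a finite family of quadrature sets $\Omega_1,\dots,\Omega_\ell$ so that $\partial\Omega_i\cap\partial\Omega_j$ is finite for $i\neq j$. A \emph{vertex} is a point lying on at least two of the $\partial\Omega_i$. The \emph{degree} of the arrangement is the sum $d$ of the degrees $d_i$ of the $\Omega_i$. Its \emph{depth} is the largest number of the $\Omega_i$ having a point in common.
\end{definition}

\begin{definition} By a \emph{fixed point} of $\sigma$ we always mean a fixed point $a$ in the open set $\Omega$. It is \emph{attracting}, \emph{neutral} or \emph{repelling} according as $|\partial_{\overline z}\sigma(a)|$ is $<1$, $=1$ or $>1$ in a local coordinate.
\end{definition}

\subsection{Statement of Main Results} Our first result is a linear B\'ezout theorem. The domains may have any connectivity, and in the first assertion they may have cusps and double points.

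\begin{thmx}\label{thmA} Let $\Omega_1$, $\Omega_2$ be quadrature sets of degrees $m$, $n$, and assume $\partial\Omega_1\cap\partial\Omega_2$ is finite. Then
\[ \#(\partial\Omega_1\cap\partial\Omega_2)\leq16(m+n). \]
Assume moreover that $m,n\geq2$, that both sets are non-singular, and that neither reflection has a neutral fixed point in $\overline{\Omega_1}\cap\overline{\Omega_2}$. If the two reflections together have $k$ repelling fixed points there, then
\[ \#(\partial\Omega_1\cap\partial\Omega_2)\leq4(m+n)-8+4k. \]
For all $m,n\geq2$ there are examples with $k=0$ in which equality holds.
\end{thmx}

\begin{cor}\label{determined} Two quadrature domains of degree at most $d$ which share more than $32d$ boundary points have the same boundary. If $f$, $g$ are polynomials which are univalent in $\mathbb{D}$, then $f(\mathbb{T})$ and $g(\mathbb{T})$ either coincide or meet in at most $16(\deg f+\deg g)$ points.
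\end{cor}

Linear growth cannot be improved here: for small $\varepsilon>0$ the image of $\mathbb{T}$ under $z+\varepsilon z^d$ meets $\mathbb{T}$ in $2d-2$ points. Our second result treats any number of domains.

\begin{thmx}\label{thmB} An arrangement of degree $d$ and depth $p$ has at most $240\,pd$ vertices.
\end{thmx}

The order $pd$ is optimal for all $1\leq p\leq d$ with $d\geq2$. For $p\geq2$ take $\lfloor d/p\rfloor$ well-separated clusters of $p$ pairwise crossing discs, and for $p=1$ take a chain of tangent discs. For discs the upper bound $O(pd)$ is known \cite{Sha91}, so up to a constant a quadrature domain of degree $d$ behaves like $d$ disjoint discs. When the overlaps are shallow, the bound of Lee--Makarov survives with no loss.

\begin{thmx}\label{thmC} Consider an arrangement of degree $d\geq3$ consisting of non-singular sets with transverse boundaries. Assume that no point lies in three of the $\overline{\Omega_i}$, and that each fixed point of $\sigma_i$ lying in some $\overline{\Omega_j}$, $j\neq i$, is attracting. Then there are at most $6d-12$ vertices, and $\Chat\setminus\bigcup_i\overline{\Omega_i}$ has at most $2d-4$ components. Both bounds are attained for every $d\geq3$.
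\end{thmx}

\begin{rem} We do not claim that the constants $16$ and $240$ are sharp, and we do not know whether the term $4k$ in Theorem \ref{thmA} is needed. The proofs use the univalence of each domain, so they do not bound the self-intersections of $r(\mathbb{T})$ for a single multivalent rational map $r$.
\end{rem}

In Section \ref{model_sec} we put an arrangement in general position, and in Section \ref{index_sec} we relate its crossings to fixed points. Section \ref{plane_sec} constructs a surface in $\PP$ and proves Theorem \ref{thmC}. Section \ref{quadric_sec} constructs a surface in $\Chat\times\Chat$ and proves Theorem \ref{thmA}. Theorem \ref{thmB} is proved in Section \ref{sampling_sec}.

\section{Generic models}\label{model_sec}

In this section we remove the degeneracies of an arrangement. Our later arguments are topological, so the perturbed map $r$ only has to be holomorphic near finitely many points.

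\begin{notation} Given an arrangement, we write $C=\bigsqcup C_i$ and $X=\bigsqcup X_i$ for the disjoint unions of the surfaces of Notation \ref{double}, and $r_0:C\to\Chat$ for the holomorphic map given there. Let $M:=\Chat\times\Chat$ and $\kappa(z,w):=(\overline w,\overline z)$. Points of $\Delta:=\operatorname{Fix}(\kappa)=\{w=\overline z\}$ are called \emph{real}. To a smooth map $r:C\to\Chat$ we associate
\[ \nu_r:=(r,\overline{r\circ\tau}):C\to M, \qquad\text{so that } \nu_r\circ\tau=\kappa\circ\nu_r. \]
Note that $\nu_{r_0}$ is holomorphic.
\end{notation}

\begin{prop}\label{birational} The map $\nu_{r_0}$ is injective outside a finite set. If $C'$ is a component of $C$ and $\Omega'$ is the corresponding domain, then the real points of the irreducible curve $\nu_{r_0}(C')$ are, up to a finite set, the points $(z,\overline z)$ with $z\in\partial\Omega'$.
\end{prop}

\begin{proof} Suppose $x\in\partial X\cap C'$ and $y\in C'$ have the same image. Then $r_0(y)=r_0(\tau y)=r_0(x)\notin\Omega'$. One of $y$, $\tau y$ lies in $X$, so $y\in\partial X$. Hence $y=x$ for all but finitely many $x$, and so $C'$ maps with degree one onto its image. A real point with a single preimage in $C'$ comes from a point fixed by $\tau$, which gives the second assertion. Since the boundaries of different domains meet in finite sets, different components of $C$ have different images.
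\end{proof}

\begin{definition}\label{model} A \emph{model} is a smooth map $r:C\to\Chat$, homotopic to $r_0$, so that:
\begin{enumerate}
\item $r$ restricts to an orientation-preserving embedding of each $X_i$,
\item $\nu:=\nu_r$ is an immersion which pulls back the standard K\"ahler form of $M$ to a positive area form, and
\item $\nu$ is injective except for finitely many transverse double points, called \emph{nodes}, and $r$ is holomorphic near their preimages.
\end{enumerate}
We set $D_i:=r(X_i)$ and $\sigma_i:=r\circ\tau\circ(r|_{X_i})^{-1}:D_i\to\Chat$.
\end{definition}

Each $D_i$ is a compact surface with smooth boundary. The preimages of the nodes form a $\tau$-invariant set, so $\nu$ is holomorphic near them and every node is a positive intersection. Discarding components of $C$ turns a model into another model.

\begin{notation}\label{nodes} There are three kinds of nodes.
\begin{enumerate}
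\item A real node with both preimages in $\partial X$ is a \emph{crossing}. The crossings are the points of $\partial D_i\cap\partial D_j$, $i\neq j$, and the two boundaries are transverse there. Their number is $c$.
\item A real node with preimages $x\neq\tau x$ is a fixed point of some $\sigma_i$ in $\interior D_i$. Near it $\sigma_i$ is anti-holomorphic, and transversality says that it is not neutral. We let $\rho$ and $\alpha$ be the total numbers of repelling and attracting fixed points, and $\rho_i$, $\alpha_i$ the numbers for $\sigma_i$.
\item The other nodes form pairs interchanged by $\kappa$. The number of pairs is $\delta$.
\end{enumerate}
Since there are no triple points, no three boundaries meet, no fixed point lies on a boundary, and no two reflections share a fixed point.
\end{notation}

\begin{prop}\label{exist} An arrangement of depth $p$ has models $r$, arbitrarily $C^1$-close to $r_0$, so that $c$ is at least the number of vertices and no point lies in more than $p+1$ of the $D_i$.
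\end{prop}

\begin{proof} Let $Z\subset C$ be the finite $\tau$-invariant set where $\nu_{r_0}$ fails to be injective or immersive. The vertices belong to $r_0(Z)$, and after a rotation we may assume $\infty\notin r_0(Z)$. For each $a\in r_0(Z)$ fix a bump function $\varphi_a$ equal to $1$ near $a$, with pairwise disjoint supports in $\mathbb{C}$. Fix disjoint closed coordinate discs $E_x$ centered at the points $x\in Z$, whose coordinates satisfy $\zeta_{\tau x}\circ\tau=\overline{\zeta_x}$. We take them so small that $\varphi_{r_0(x)}=1$ near $r_0(E_x)$. Let $E$ be their union, and $E'$ the union of the concentric discs of half the radius.

By compactness, if $r$ is sufficiently $C^1$-close to $r_0$, then $\nu_r$ satisfies Condition (2) of Definition \ref{model} outside $E'$, and all its multiple points come from $E'$. We make three perturbations, each much smaller than the one before, and each keeping $r$ holomorphic near $E$.

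\emph{Step 1.} For each vertex $a$ choose $i\neq j$ with $a\in\partial\Omega_i\cap\partial\Omega_j$. Arbitrarily near $a$ there are smooth points $a_i\in\partial\Omega_i$ and $a_j\in\partial\Omega_j$ whose tangents are not parallel. Indeed, otherwise both boundaries would contain segments of the same line, contradicting Proposition \ref{birational}. Post-compose $r_0|_{C_i}$ with the diffeomorphism $z\mapsto z+(a_j-a_i)\varphi_a(z)$. This creates a transverse intersection of the boundaries near $a$, which survives the later steps. Only one set is moved near each vertex, so no point lies in more than $p+1$ of the resulting open sets $\Omega_i'$.

\emph{Step 2.} Take a smooth vector field on $C$ which is holomorphic near $E$ and points into $X$ along $\partial X$. Pre-compose with its flow for a short time. Now $r$ embeds $X_i$ as a compact subset of $\Omega'_i$, and this too survives the last step.

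\emph{Step 3.} Near each $E_x$ add to $r$ a small cubic polynomial $A_x(\zeta_x)$, cut off outside a neighborhood of $E_x$. This adds $(A_x,B_x)$ to $\nu_r$ on $E_x$, where $B_x(\zeta)=\overline{A_{\tau x}(\overline\zeta)}$. For the moment regard the coefficients of all the $A_x$, $B_x$ as independent complex parameters. Cubics can interpolate values at three points, or values and derivatives at two points. Hence, within $E$, a failure of immersivity imposes $2$ independent conditions at $1$ variable point, a tangency imposes $3$ conditions at $2$ points, and a triple point imposes $4$ conditions at $3$ points. The bad parameters therefore lie in countably many complex submanifolds of positive codimension. The relations between $A_{\tau x}$ and $B_x$ define a real form of the parameter space, and this meets each such submanifold in a set of measure zero. So almost every small choice of the $A_x$ gives a model.
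\end{proof}

\begin{rem}\label{stability} Suppose $\Omega_i$ is non-singular. Then all maps $C^1$-close to $r_0$ are injective on a fixed neighborhood of $X_i$, so the fixed points of the models stay away from $\partial D_i$. They can accumulate only at fixed points of the original reflection. Near a non-neutral one there is exactly one, and it has the same type.
\end{rem}

\begin{prop}\label{adjunction} Every model satisfies $\chi(X)=2d-d^2+c+\rho+\alpha+2\delta$.
\end{prop}

\begin{proof} The class of $\nu(C)$ has bidegree $(d,d)$. Its self-intersection is $2d^2$, and $c_1(M)$ takes the value $4d$ on it. There are $c+\rho+\alpha+2\delta$ double points, all positive. The adjunction formula for a symplectic immersion gives
\[ 4d=\chi(C)+2d^2-2(c+\rho+\alpha+2\delta), \]
and $\chi(C)=2\chi(X)$.
\end{proof}

\section{Crossings and fixed points}\label{index_sec}

We fix a model. The two results of this section both follow from the Poincar\'e--Hopf theorem.

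\begin{notation}\label{collar} Near $\partial X$ we use conformal coordinates $s+iu$ in which $X=\{u\geq0\}$ and $\tau(s,u)=(s,-u)$. We set $\eta(s):=\partial_ur(s,0)$. This vector is transverse to $\partial D_i$ and points into $D_i$, and it is normal to $\partial D_i$ near a crossing. On $\interior D_i\cap\mathbb{C}$, away from the fixed points, we consider the vector field
\[ v_i(z):=\frac{z-\sigma_i(z)}{|z-\sigma_i(z)|^2}=\frac1{\overline z-S_i(z)}, \qquad S_i:=\overline{\sigma_i}, \]
which we set equal to $0$ where $\sigma_i=\infty$. Since $r(s,u)-r(s,-u)=2u\eta(s)+O(u^3)$, the length of $v_i$ tends to $\infty$ at $\partial D_i$, and its direction tends to that of $\eta$.
\end{notation}

\begin{prop}\label{index1} We have $\rho_i-\alpha_i=d_i-\chi(D_i)$.
\end{prop}

\begin{proof} After a M\"obius change of coordinate, $\infty$ is a regular value of $r$ lying outside $D_i$. The zeros of $v_i$ are the poles of $S_i$, and there $v_i\sim-1/S_i$. These poles correspond to all the preimages of $\infty$ under the degree $d_i$ map $\overline{r\circ\tau}$ on $C_i$, so their indices add up to $d_i$. At a fixed point the index is that of $z-\sigma_i(z)$, namely $+1$ if it is attracting and $-1$ if it is repelling. As $v_i$ points inward near $\partial D_i$, we get $d_i+\alpha_i-\rho_i=\chi(D_i)$.
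\end{proof}

\noindent Summing over $i$ and comparing with Proposition \ref{adjunction}, we obtain the quadratic bound
\begin{equation}\label{quadratic} \frac c2+\rho=\binom d2-\delta\leq\binom d2. \end{equation}

\begin{prop}\label{index2} Let $i\neq j$ and $W:=D_i\cap D_j$. Let $c_{ij}$ be the number of crossings of $\partial D_i$ with $\partial D_j$. Let $\rho_W$, $\alpha_W$ be the numbers of repelling and attracting fixed points of $\sigma_i$ and $\sigma_j$ in $W$. Then
\[ \frac{c_{ij}}2\leq\chi(W)+\rho_W-\alpha_W. \]
\end{prop}

\begin{proof} Choose the coordinate so that $\infty\notin W$ and no node has an infinite coordinate. In $\interior W$ consider
\[ v_i-v_j=\frac{S_i-S_j}{(\overline z-S_i)(\overline z-S_j)}. \]
Each zero corresponds to a node. Near it $S_i-S_j$ is holomorphic with a simple zero, so the index is $+1$. The fixed points contribute $\alpha_W-\rho_W$ as before. Hence the winding number of $v_i-v_j$ along curves running just inside $\partial W$ is at least $\alpha_W-\rho_W$.

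We now compute this winding number. The surface $W$ has $c_{ij}$ convex corners. Near a side lying in $\partial D_i$ the field $v_i$ dominates, and near a side lying in $\partial D_j$ the field $v_j$ dominates. Near a corner their directions are close to the two inner normals, which are linearly independent. It follows that $v_i+v_j$ has winding number $\chi(W)$. Along the sides, $v_i-v_j$ turns as $v_i+v_j$ does. At a corner with exterior angle $\vartheta\in(0,\pi)$, the field $v_i+v_j$ turns through $\vartheta$, while $v_i-v_j$ turns through $\vartheta-\pi$. So the winding number of $v_i-v_j$ is $\chi(W)-c_{ij}/2$.
\end{proof}

\section{A surface in $\PP$}\label{plane_sec}

We will use the following two cases of the Thom conjecture.

\begin{thm}[\cite{KM94}, \cite{MST96}]\label{thom} Let $\Sigma$ be a closed, connected, oriented, smoothly embedded surface of genus $g$.
\begin{enumerate}
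\item If $\Sigma\subset\PP$ has degree $e\geq1$, then $g\geq(e-1)(e-2)/2$. Equivalently, $\chi(\Sigma)\leq3e-e^2$.
\item If $\Sigma\subset\Chat\times\Chat$ has bidegree $(a,b)$ with $a,b\geq1$, then $g\geq(a-1)(b-1)$.
\end{enumerate}
\end{thm}

\begin{rem}\label{resolve} A transverse double point of an oriented surface, of either sign, can be \emph{resolved} by replacing two small discs with an annulus. This preserves the orientation and the homology class, and lowers the Euler characteristic by $2$. If the image of the surface is connected, then resolving all double points gives a connected surface.
\end{rem}

We fix a model, and begin by removing its real nodes.

\begin{construction}\label{smoothing} Near a crossing there are holomorphic coordinates $(x,y)$ on $M$ in which $\kappa$ is complex conjugation, $\nu(C)=\{xy=0\}$, and $\nu(X)$ is the union of the upper half-planes of the two axes. Replace $\{xy=0\}$ by $\{xy=-\varepsilon^2\}$, and take $\{\im x\geq0\}$ as the new half.

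Near a fixed point of $\sigma_i$, use the coordinates $x=z-\sigma_i(\overline w)$ and $y=w-S_i(z)$. Then $\kappa(x,y)=(\overline y,\overline x)$, $\nu(C)=\{xy=0\}$ and $\nu(X)=\{y=0\}$. Replace $\{xy=0\}$ by $\{xy=\varepsilon^2\}$, and take $\{|x|\geq\varepsilon\}$ as the new half. Its boundary is the circle $|x|=\varepsilon$ in $\Delta$, oriented clockwise in $x$. On $\Delta$ we have $x=z-\sigma_i(z)$. So in the $z$-plane this circle runs clockwise about an attracting point, and counterclockwise about a repelling one.

For small $\varepsilon$ we join these local pieces to the rest of $\nu(C)$ by a $\kappa$-invariant cut-off. We obtain a surface $\wt C=\wt X\cup\tau\wt X$ and an immersion $\wt\nu=(\wt r,\overline{\wt r\circ\tau})$, where $\wt r$ has degree $d$ and is an orientation-preserving local diffeomorphism along $\partial\wt X$. The double points of $\wt\nu$ are the $2\delta$ non-real nodes, and $\wt\nu^{-1}(\Delta)=\partial\wt X$. The curves $\wt r(\partial\wt X)$ are disjoint and simple, and we call them \emph{ovals}. Each replacement lowers $\chi(X)$ by $1$, so Proposition \ref{adjunction} gives
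\begin{equation}\label{chitilde} \chi(\wt X)-2\delta=2d-d^2. \end{equation}
\end{construction}

\begin{notation} Let $N(z)$ be the number of the $D_i$ which contain $z$. For $z$ off the ovals, let $\wt N(z)$ be the local degree of $\wt r|_{\wt X}$ over $z$. This function agrees with $N$ away from the real nodes, and it increases by $1$ when an oval is crossed from right to left. Let $U_j$ be the closure of $\{\wt N\geq j\}$ for $j\geq1$, and let $H$ be the closure of $\{\wt N=0\}$.

By Construction \ref{smoothing}, $U_j$ is obtained from $\{N\geq j\}$ by rounding the corners, adding a small disc about each repelling fixed point $a$ with $N(a)=j-1$, and removing a small disc about each attracting fixed point $a$ with $N(a)=j$. In particular $\wt N\geq0$, $U_{j+1}\subset\interior U_j$ and $\chi(H)=2-\chi(U_1)$. As oriented curves, the ovals add up to $\sum_j\partial U_j$. We measure the deep overlaps by
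\[ P:=\sum_{j\geq3}(j-2)e_j, \qquad e_j:=\sum_{U\text{ a component of }U_j}|\chi(U)|. \]
\end{notation}

\begin{prop}\label{levels} We have $\sum_j\chi(U_j)=d$ and $\sum_j(j-1)\chi(U_j)\geq c/2+\rho$.
\end{prop}

\begin{proof} Apply the additivity of the Euler characteristic to the identities
\[ \sum_j\mathbf{1}_{\{N\geq j\}}=\sum_i\mathbf{1}_{D_i}, \qquad \sum_j(j-1)\mathbf{1}_{\{N\geq j\}}=\sum_{i<i'}\mathbf{1}_{D_i\cap D_{i'}}. \]
The first gives $\sum_j\chi(U_j)=\sum_i\chi(D_i)+\rho-\alpha$, which equals $d$ by Proposition \ref{index1}. The second gives
\[ \sum_j(j-1)\chi(U_j)=\sum_{i<i'}\chi(D_i\cap D_{i'})+\sum_{a\text{ rep.}}N(a)-\sum_{a\text{ attr.}}(N(a)-1). \]
A fixed point $a$ of $\sigma_i$ lies in $D_{i'}$ for exactly $N(a)-1$ indices $i'\neq i$. Summing Proposition \ref{index2} over all pairs shows that the right side is at least $c/2+\rho$.
\end{proof}

Next we close up $\wt X$. The ovals bounding $U_1$ will be capped from the outside, and all the others from the inside.

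\begin{construction}\label{caps} Assume $H\neq\emptyset$, and choose the coordinate so that $\infty\in\interior H$. Identify $\PP$ with the space of unordered pairs $\{z,z'\}$ of points of $\Chat$. The pairs $\{z,z\}$ form a conic $Q$, which we identify with $\Chat$. Define
\[ \Pi:\wt X\to\PP, \qquad \Pi(x):=\{\wt r(x),\wt r(\tau x)\}. \]
This is $\wt\nu$ followed by the quotient map $M\to M/\kappa=\PP$, $(z,w)\mapsto\{z,\overline w\}$. Hence $\Pi$ immerses $\interior\wt X$ in $\PP\setminus Q$ with exactly $\delta$ transverse double points, and maps $\partial\wt X$ onto the ovals in $Q$.

On pairs of finite points use the coordinates $\xi=(z+z')/2$ and $t=(z-z')^2/4$, so that $Q=\{t=0\}$. Near an oval $\gamma(s)$, with $(s,u)$ and $\eta$ as in Notation \ref{collar}, both coordinates of $\Pi$ are even in $u$:
\[ \xi=\gamma(s)+O(u^2), \qquad t=u^2\eta(s)^2+O(u^4). \]
So they are smooth functions of $(s,u^2)$, and the image is a smooth collar leaving $Q$ in the normal direction $\eta^2$. After an isotopy fixing $Q$, we may assume that for some $\varepsilon_0>0$ the image of $\Pi$ meets $\{\xi\in U_1,\ |t|\leq\varepsilon_0\}$ exactly in the straight collars
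\[ \left\{\left(\gamma(s),\lambda\,\eta(s)^2/|\eta(s)|^2\right): 0\leq\lambda\leq\varepsilon_0\right\}. \]

Since $\eta$ is transverse to the ovals, $\eta^2$ has total winding number $2\chi(U)$ along the boundary of each component $U$ of $U_j$. So for $j\geq2$ there is a smooth function $g_j:U_j\to\overline{\mathbb{D}}$ with boundary values $\eta^2/|\eta|^2$ and with exactly $2e_j$ zeros, all non-degenerate. We choose the zeros of different $g_j$ to be distinct. Fix
\[ 0<\varepsilon_2\ll\varepsilon_3\ll\dots<\varepsilon_0. \]
For each $j\geq2$, remove the part $\lambda<\varepsilon_j$ of the collars over $\partial U_j$, and attach the graph $t=\varepsilon_jg_j(\xi)$ over $U_j$. Along $\partial U_1$ attach $H\subset Q$. After rounding corners we obtain an immersed closed surface $\Sigma_0$. We orient it so that it is homologous to the cycle
\begin{equation}\label{cycle} -\Pi(\wt X)+\sum_{j\geq2}U_j-H. \end{equation}
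\end{construction}

\begin{thm}\label{holes} If $d\geq3$, then $\chi(H)\leq2d-4+2P$.
\end{thm}

\begin{proof} We may assume $H\neq\emptyset$. We first count the double points of $\Sigma_0$. The cap $H$ creates none. The graph over $U_j$ misses the collars over $\partial U_k$ for $k<j$, since these lie over the complement of $U_j$. It also misses them for $k>j$, since they now begin at height $\varepsilon_k>\varepsilon_j$. For $2\leq j<k$ the two graphs meet where $g_k=(\varepsilon_j/\varepsilon_k)g_j$, so they meet transversally at $2e_k$ points near the zeros of $g_k$. There are no triple points, because the zeros of the $g_j$ are distinct. So $\Sigma_0$ has $\delta+2P$ double points. Let $\Sigma$ be the embedded surface obtained by resolving them.

The surface $\Sigma$ is connected. Indeed, the images in $M$ of any two components of $C$ have positive intersection number. So $\nu(C)$ is connected, and therefore so are $\wt\nu(\wt C)$ and its quotient $\Pi(\wt X)$. Every cap has non-empty boundary, so Remark \ref{resolve} applies.

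To find the degree of $\Sigma$, intersect the cycle (\ref{cycle}) with the line $L=\{\{a,z\}:z\in\Chat\}$, where $a\in\interior H$ is generic. On $\wt X$, the local degrees of $\wt r$ and $\wt r\circ\tau$ over $a$ are $0$ and $-d$. Hence $\Pi(\wt X)\cdot L=-d$. The line meets $Q$ only at $a$, with multiplicity $2$. So $\Sigma$ has degree $d-2\geq1$.

Finally, $\sum_{j\geq2}\chi(U_j)=d-2+\chi(H)$ by Proposition \ref{levels}. Using (\ref{chitilde}) we get
\begin{align*} \chi(\Sigma)&=\chi(\wt X)+\chi(H)+\sum_{j\geq2}\chi(U_j)-2(\delta+2P)\\ &=3d-d^2-2+2\chi(H)-4P. \end{align*}
By Theorem \ref{thom}(1) this is at most $3(d-2)-(d-2)^2=7d-d^2-10$, which is the claim.
\end{proof}

\begin{cor}\label{main} If $d\geq3$, then $c/2+\rho\leq3d-6+3P$. For every $d$ we have $c/2+\rho\leq3d+3P$.
\end{cor}

\begin{proof} By Proposition \ref{levels},
\[ \frac c2+\rho\leq\sum_{j\geq2}\chi(U_j)+\sum_{j\geq3}(j-2)\chi(U_j)\leq d-2+\chi(H)+P. \]
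For $d\geq3$ apply Theorem \ref{holes}. For $d\leq2$ use (\ref{quadratic}) instead.
\end{proof}

\noindent For a single set we recover linear bounds of the kind proved dynamically in \cite{LM16}.

\begin{cor}\label{single} Let $\beta_i$ be the number of components of $\partial D_i$. Then $\rho_i\leq3d_i$ and $\alpha_i+\beta_i\leq4d_i$.
\end{cor}

\begin{proof} For the model consisting of $C_i$ alone we have $\wt N\leq2$, so $P=0$ and Corollary \ref{main} gives the first bound. The planar surface $D_i$ has at most $d_i$ components, so $\beta_i\leq2d_i-\chi(D_i)$. Proposition \ref{index1} then gives $\alpha_i+\beta_i\leq d_i+\rho_i$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thmC}.} Take a model close to $r_0$. By transversality, the family $(D_i)$ is isotopic to $(\overline{\Omega_i})$. By Remark \ref{stability}, no repelling fixed point lies in two of the $D_i$. So $\wt N\leq2$ and $P=0$, and Corollary \ref{main} gives $c\leq6d-12$.

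Let $K$ be a component of $\bigcup_iD_i$, let $d_K$ be the total degree of the domains forming it, and let $h_K$ be the number of components of $\Chat\setminus K$. These components are discs. If $d_K\geq3$, Theorem \ref{holes} applied to the domains forming $K$ gives $h_K\leq2d_K-4$. If $d_K\leq2$, then $K$ comes from at most two round discs or from one domain of degree $2$. In both cases $h_K\leq1$, in the latter by Proposition \ref{index1} and (\ref{quadratic}). So the number of components of $\Chat\setminus\bigcup_iD_i$ is
\[ 1+\sum_K(h_K-1)\leq1+\sum_K\max(2d_K-5,0)\leq2d-4. \]
Both bounds are attained in Example \ref{discs}. \qed

\section{A surface in $\Chat\times\Chat$}\label{quadric_sec}

In this section we prove Theorem \ref{thmA}. We fix a model of two sets of degrees $m$, $n$. The construction of Section \ref{plane_sec} would already give a linear bound, but the following one is more efficient.

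\begin{notation} We set $W:=D_1\cap D_2$, and let $V$ be the closure of $\Chat\setminus(D_1\cup D_2)$. We regard $W$ and $V$ as subsets of the diagonal of $\Chat\times\Chat$. We define $\rho_W$, $\alpha_W$ as in Proposition \ref{index2}, and set
\[ \Gamma_1:=\{(z,\sigma_1(z)):z\in D_1\}, \qquad \Gamma_2:=\{(\sigma_2(z),z):z\in D_2\}, \]
with the orientations of $D_1$, $D_2$. Let $F$ be the number of points at which the interiors of $\Gamma_1$ and $\Gamma_2$ meet. These are the interior fixed points of $\sigma_2\circ\sigma_1$.
\end{notation}

The diffeomorphism $(z,w)\mapsto(z,\overline w)$ takes $\nu(X_1)$, $\nu(\tau X_2)$ and $\Delta$ to $\Gamma_1$, $\Gamma_2$ and the diagonal. So each of the $F$ points is a transverse intersection off the diagonal, and it accounts for a pair of non-real nodes in $\nu(C_1)\cap\nu(C_2)$. All nodes are positive, and $\nu(C_1)\cdot\nu(C_2)=2mn$. Therefore
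\begin{equation}\label{bezout} c+2F\leq2mn. \end{equation}

\begin{construction}\label{glue} Since $\partial W-\partial V=\partial D_1+\partial D_2$, the chain
\[ \Sigma_0:=-\Gamma_1-\Gamma_2+W-V \]
is a cycle. Along each boundary arc between crossings, one $\Gamma_i$ is attached to exactly one of $W$, $V$. It is not tangent to the diagonal there, and we round the corner.

At a crossing use the coordinates $(x,y)$ of Construction \ref{smoothing}. After changing signs, $\Sigma_0$ consists of the half-planes $\{y=0,\ \im x\geq0\}$ and $\{x=0,\ \im y\geq0\}$, together with two opposite quadrants of $\mathbb{R}^2$. Thus, for a suitable real basis $a_1,b_1,a_2,b_2$ of $\mathbb{C}^2$, it is the cone over the hexagon
\[ a_1,\ b_1,\ -a_1,\ -a_2,\ b_2,\ a_2. \]
This hexagon lies in the $3$-sphere bounding the convex hull of the points $\pm a_i$, $\pm b_i$. It is unknotted, because it bounds the disc formed by the four faces
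\[ [b_1,a_1,a_2],\quad[b_1,a_2,b_2],\quad[b_1,b_2,-a_2],\quad[b_1,-a_2,-a_1]. \]
So we may replace the cone by a smooth disc. In this way $\Sigma_0$ becomes an immersed closed oriented surface.
\end{construction}

\begin{prop}\label{connected} If every component of $D_1$ and of $D_2$ has a crossing on its boundary, then $\Sigma_0$ is connected.
\end{prop}

\begin{proof} Let $\Sigma'$ be a component of the abstract surface $\Sigma_0$. It contains a component of $\Gamma_1$ or $\Gamma_2$, and hence a crossing together with the four pieces meeting there. Let $N'(z)$ count the components of $D_1$ and $D_2$ which contain $z$ and whose graphs belong to $\Sigma'$. Let $\phi$ be $1$ on the components of $W$ in $\Sigma'$, $-1$ on the components of $V$ in $\Sigma'$, and $0$ elsewhere. Since $\Sigma'$ is a cycle, $\phi-N'$ is constant off $\partial D_1\cup\partial D_2$. In the quadrant of $V$ at the crossing its value is $-1$. As $N'=0$ on $\interior V$, we get $\phi=-1$ on all of $\interior V$. So every component $\Sigma'$ contains the non-empty set $V$.
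\end{proof}

\begin{thm}\label{pair} If $m,n\geq2$, then $c\leq4(m+n)-8+4\rho_W$.
\end{thm}

\begin{proof} We may assume $c>0$. Discarding the components which have no crossing leaves $c$ unchanged, and does not increase $m$, $n$ or $\rho_W$. If one of the degrees drops to $1$, then (\ref{bezout}) gives $c\leq2\max(m,n)\leq4(m+n)-8$ for the original $m$, $n$. So we may assume that Proposition \ref{connected} applies.

The sets $W$ and $V$ meet exactly at the $c$ crossings, and the $\Gamma_i$ are attached to their union along circles. Also $\chi(V)=2-\chi(D_1)-\chi(D_2)+\chi(W)$. Hence
\[ \chi(\Sigma_0)=\chi(D_1)+\chi(D_2)+\chi(W)+\chi(V)-c=2+2\chi(W)-c. \]
Each $\Gamma_i$ is embedded. Its interior meets the diagonal transversally at the fixed points of $\sigma_i$, none of which lies in $V$. So $\Sigma_0$ has $F+\rho_W+\alpha_W$ double points. Resolving them gives a connected embedded surface $\Sigma$ of genus
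\[ g=\frac c2-\chi(W)+F+\rho_W+\alpha_W\leq F+2\rho_W, \]
where we used Proposition \ref{index2}.

Let $a\in\interior V$ be generic. Under the first projection, the pieces $-\Gamma_1$, $-\Gamma_2$, $W$ and $-V$ have local degrees $0$, $n$, $0$ and $-1$ over $a$. So this projection has degree $n-1$ on $\Sigma$, and by symmetry the second has degree $m-1$. Theorem \ref{thom}(2) now gives
\[ F\geq(m-2)(n-2)-2\rho_W. \]
Substituting in (\ref{bezout}) completes the proof.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thmA}.} Take a model as in Proposition \ref{exist}, so that $\#(\partial\Omega_1\cap\partial\Omega_2)\leq c$. If $\min(m,n)=1$, the first bound follows from (\ref{bezout}). Otherwise it follows from Theorem \ref{pair}, since $\rho_W\leq3(m+n)$ by Corollary \ref{single}. Under the additional hypotheses, Remark \ref{stability} shows that $\rho_W\leq k$ for models close enough to $r_0$, which gives the second bound. Equality holds in Example \ref{discs}, where the reflections have no fixed points. \qed

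\vspace{2mm}

\noindent\emph{Proof of Corollary \ref{determined}.} If the two boundaries meet in a finite set, apply Theorem \ref{thmA}. Otherwise the two irreducible curves of Proposition \ref{birational} coincide, so the boundaries agree up to a finite set. Both are closed and have no isolated points, so they are equal. \qed

\begin{rem} In Theorem \ref{thmA}, a point at which both boundaries are smooth may be counted with its intersection multiplicity $\mu$. Indeed, in a local conformal coordinate the boundaries are $\mathbb{R}$ and the graph of a real function $h$ vanishing to order $\mu$ at $0$. There are arbitrarily small real polynomials $q$ of degree less than $\mu$ so that $h-q$ has $\mu$ simple real zeros near $0$. Using $z\mapsto z+iq(z)$ in place of the translation in Step 1 of Proposition \ref{exist} creates $\mu$ crossings. So the order of contact of two quadrature domains is also at most linear in their degrees.
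\end{rem}

\section{Arrangements of arbitrary depth}\label{sampling_sec}

In a deep arrangement the error term $P$ of Corollary \ref{main} may be much larger than $c$. However, a crossing involves two sets, and it contributes to $P$ only when it is covered by a third. Passing to a sparse random subfamily therefore makes this part of the error small compared with $c$.

\begin{notation} Fix a model, and choose on each component of each $\partial D_i$ a point which is not a crossing. These points and the fixed points of $\sigma_i$ are the \emph{marks} of $D_i$. By Corollary \ref{single}, there are at most $7d$ marks in all. We set $k(a):=N(a)-1$ if $a$ is a mark, and $k(a):=N(a)-2$ if $a$ is a crossing. Thus $k(a)$ counts the sets which contain $a$ but play no part in defining it. We also fix a point $a_0$ which lies on no boundary and is not a fixed point.
\end{notation}

\begin{prop}\label{penalty} With the sum taken over all marks and crossings, we have
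\[ P\leq\sum_ak(a)+2\binom{N(a_0)}3. \]
\end{prop}

\begin{proof} If $U_j=\Chat$, then $j\leq N(a_0)$. Such levels contribute at most
\[ 2\sum_{j=3}^{N(a_0)}(j-2)\leq2\binom{N(a_0)}3. \]
For any other component $U$ of a set $U_j$, the number $|\chi(U)|$ is at most the number of ovals bounding $U$. Give each oval in $\partial U_j$ the weight $\max(j-2,0)$. It remains to bound the total weight by $\sum_ak(a)$.

An oval which passes by no crossing either surrounds a fixed point $a$, or is a component of some $\partial D_i$ carrying a mark $a$. In both cases $j\leq k(a)+2$, so its weight is at most $k(a)$. Every other oval has at least two rounded corners, since the curves $\partial D_i$ are simple. A crossing $a$ produces two such corners, at the levels $k(a)+1$ and $k(a)+2$. Distribute the weight of each oval equally among its corners. Then each crossing $a$ receives at most $k(a)$.
\end{proof}

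\noindent\emph{Proof of Theorem \ref{thmB}.} Take a model as in Proposition \ref{exist}. It suffices to bound $c$. We have $N\leq p+1$, so $k(a)\leq p$ for every mark or crossing $a$.

Retain each $C_i$ independently with probability $\theta:=1/(12p)$, and let $c'$, $d'$, $P'$ be the quantities attached to the retained model. Then $\mathbb{E}c'=\theta^2c$ and $\mathbb{E}d'=\theta d$. A crossing survives with probability $\theta^2$, and a mark with probability $\theta$. Given that it survives, the expected number of further retained sets containing it is at most $\theta p$. Since $2\binom{p+1}3\leq p^3$, Proposition \ref{penalty} gives
\[ \mathbb{E}P'\leq\theta p\,(\theta^2c+7\theta d)+(\theta p)^3. \]
By Corollary \ref{main}, the inequality $c'/2\leq3d'+3P'$ always holds. Taking expectations, and using $\theta p=1/12$ and $p\leq d$, we get
\[ \frac{\theta^2c}2\leq3\theta d+\frac{\theta^2c+7\theta d}4+\frac{\theta d}{48}. \]
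Therefore $\theta^2c/4\leq5\theta d$, that is, $c\leq20d/\theta=240\,pd$. \qed

\end{document}
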